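\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}[1]{\boldsymbol{#1}}
\newcommand{\ob}[1]{\overline{\boldsymbol{#1}}}
\newcommand{\V}{\boldsymbol{\mathrm{V}}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title{Existence and Regularity of Global Minimizers for Koiter's Nonlinear Shell Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Koiter's nonlinear shell energy, without any modification, has a global minimizer among the orientation-preserving Kirchhoff-Love deformations. The midsurface is smooth and of arbitrary shape, each component of its boundary is clamped or free, the load is of flexural order with an arbitrarily large amplitude, and the shell is sufficiently thin. Displacements and rotations are not assumed to be small. Every minimizer is shown to be regular and to solve the equilibrium equations. The result holds for a large class of stored energy functions and requires no polyconvexity. We also prove that Koiter's energy attains its infimum among the deformations with small strains, for arbitrary loads, arbitrary clamping and shells with low regularity.
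\end{abstract}

74K25, 74B20, 49J45, 49N60, 35Q74

\section{Introduction}
\label{Introduction}

A thin elastic shell responds to small loads by large displacements, while its strains remain small. This behavior fits neither of the two classical existence theories of nonlinear elasticity. The implicit function theorem gives regular solutions, but only near a known equilibrium. The method of Ball \cite{Ball77} gives global minimizers for arbitrary loads, but it requires a polyconvex stored energy function, and it does not tell whether the minimizers are regular or satisfy the equilibrium equations.

Some two-dimensional shell models are obtained in the limit of vanishing thickness. Such are the membrane model (Le Dret \& Raoult \cite{LeDretRaoult96}) and the flexural model (Friesecke, James, Mora \& M\"uller \cite{FJMM03}), each of which retains only one part of the energy. Both have minimizers; see also Ciarlet \& Coutand \cite{CiarletCoutand98}.

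Other models keep the thickness as a parameter and combine stretching with bending. The reference among them is that of Koiter \cite{Koiter66}, whose energy is quadratic in the changes of the first and second fundamental forms of the midsurface (see Ciarlet \cite{Ciarlet00}). Its membrane part is of Saint Venant-Kirchhoff type, a type of energy which is not polyconvex (Raoult \cite{Raoult86}). To our knowledge, no existence theorem has been proved for this model, even for small loads; the problem is recalled for instance in Mardare \cite{Mardare19}.

The existence theory has therefore been developed for other energies. Notions of polyconvexity on a surface are due to Ciarlet, Gogu \& Mardare \cite{CiarletGogu13} and to Anicic \cite{Anicic18}. The latter minimizes over a natural set, made of the Kirchhoff-Love deformations which preserve the orientation across the whole thickness. Energies which possess minimizers and are close to Koiter's for small strains have been constructed by Ciarlet \& Mardare \cite{CiarletMardare18}, Anicic \cite{Anicic19}, Mardare \cite{Mardare19} and Giang \cite{Giang25}. Related models are treated by Ghiba, Giang \& Ureche \cite{Ghiba26} and, with a linearized bending strain, by Giang \cite{Giang24}.

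In Sect.~\ref{Existence}, we show that Koiter's energy itself has a global minimizer on the admissible set of \cite{Anicic18}, when the shell is thin enough and the load is of the order that bends it by a finite amount. All the minimizers are regular, have uniformly small strains and solve Koiter's equilibrium equations. The theorem covers general stored energy functions, so that it is also a regularity theorem for the polyconvex ones that satisfy its assumptions. We do not claim existence on sets larger than that of \cite{Anicic18}, and we exclude in this section the points where a clamped edge meets a free edge.

The proof does not use weak lower semicontinuity at fixed thickness. We show that a deformation whose energy is small on every disc of radius equal to the half-thickness can be replaced by a regular deformation with a lower total energy. We then show that almost minimizers do not concentrate energy on such discs. The replacement is a proximal point in the sense of Moreau \cite{Moreau65}, computed at the scale of the thickness. The idea of comparing a regular solution with all competitors comes from three-dimensional elasticity near the reference configuration (John \cite{John72}, Zhang \cite{Zhang91}, Mardare \cite{Mardare11}, Spector \& Spector \cite{Spector19}). We also rely on the rigidity estimate and the compactness method of Friesecke, James \& M\"uller \cite{FJM02}, and on their use for surfaces by Ciarlet, Gratie \& Mardare \cite{CiarletGratie06}. Our treatment of the Kirchhoff-Love constraint through its curl is borrowed from linear plate theory (Brezzi \& Fortin \cite{BrezziFortin86}).

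In Sect.~\ref{Small}, we remove the restrictions on the load, on the clamped part of the boundary and on the smoothness of the shell. We prove that Koiter's energy then has a minimizer among the deformations with small strains, which are those for which the model was derived.

\section{Notations}
\label{Notations}

The Greek indices $\alpha,\beta,\sigma,\tau$ take the values $1,2$ and are summed when repeated. A domain $\omega\subset\R^2$ is a bounded connected open set with Lipschitz boundary $\gamma$, and $B(x,r)$ is the open disc with center $x$ and radius $r$. We write $H^m:=W^{m,2}$. The space of symmetric $2\times2$ matrices is $\mathbb S$, and matrices carry the Frobenius inner product. For a field $g=(g_1,g_2)$, we let $e(g):=\sym\nabla g$ and $\curl g:=\partial_1g_2-\partial_2g_1$. For two fields $\bd d$ and $\bd\psi$ with values in $\R^3$, the pair $(\bd d\cdot\partial_\alpha\bd\psi)$ is written $\bd d\cdot\nabla\bd\psi$.

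Given $\bd\psi:\omega\to\R^3$, we let
\[
a_{\alpha\beta}(\bd\psi):=\partial_\alpha\bd\psi\cdot\partial_\beta\bd\psi,\qquad a(\bd\psi):=\det(a_{\alpha\beta}(\bd\psi)),
\]
and, where $a(\bd\psi)\neq0$,
\[
\bd a_3(\bd\psi):=\frac{\partial_1\bd\psi\wedge\partial_2\bd\psi}{\sqrt{a(\bd\psi)}},\qquad
b_{\alpha\beta}(\bd\psi):=-\partial_\alpha\bd\psi\cdot\partial_\beta\bd a_3(\bd\psi).
\]
The inverse of $(a_{\alpha\beta}(\bd\psi))$ is $(a^{\alpha\beta}(\bd\psi))$. The principal curvatures $\kappa_\alpha(\bd\psi)$ are the eigenvalues of $(a^{\alpha\sigma}(\bd\psi)b_{\sigma\beta}(\bd\psi))$, and the Christoffel symbols are $\Gamma^\sigma_{\alpha\beta}(\bd\psi):=a^{\sigma\tau}(\bd\psi)\partial_\tau\bd\psi\cdot\partial_{\alpha\beta}\bd\psi$. The argument is omitted when $\bd\psi$ is the map $\bd\varphi$ which defines the undeformed midsurface.

For $Z=(Z',Z'')\in\mathbb S\times\mathbb S$, we let $\Theta(Z):=\min\{|Z|,|Z|^2\}$. The letters $C$ and $c$ denote positive constants which may change from line to line and never depend on the thickness.

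\section{An existence and regularity theorem}
\label{Existence}

Consider a shell with thickness $2\eps$ and midsurface $\bd\varphi(\omega)$, clamped along a part $\gamma_0$ of $\gamma$. A deformation $\bd\psi$ of the midsurface defines the Kirchhoff-Love deformation $\bd\psi+z\bd a_3(\bd\psi)$, $|z|\leqslant\eps$, whose Jacobian is
\[
(1-z\kappa_1(\bd\psi))(1-z\kappa_2(\bd\psi))\sqrt{a(\bd\psi)}.
\]
Following \cite{Anicic18}, we ask that this Jacobian be positive, and we let
\begin{align*}
\V^\eps:=\{&\bd\psi\in H^1(\omega;\R^3);\ a(\bd\psi)\neq0\text{ a.e.},\ \bd a_3(\bd\psi)\in H^1(\omega;\R^3),\\
&\eps|\kappa_\alpha(\bd\psi)|<1\text{ a.e.},\ \bd\psi=\bd\varphi\text{ and }\bd a_3(\bd\psi)=\bd a_3\text{ on }\gamma_0\}.
\end{align*}
If $\bd\psi\in\V^\eps$, the curl of the relation $\bd a_3(\bd\psi)\cdot\nabla\bd\psi=0$ shows that $(b_{\alpha\beta}(\bd\psi))$ is symmetric. Thus $\nabla\bd a_3(\bd\psi)$ is obtained from $\nabla\bd\psi$ by a self-adjoint map of the tangent plane with eigenvalues $-\kappa_\alpha(\bd\psi)$, and
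\begin{equation}\label{normal}
\eps|\nabla\bd a_3(\bd\psi)|\leqslant|\nabla\bd\psi|\quad\text{a.e. in }\omega.
\end{equation}
The change of metric, the change of curvature and the strain are
\begin{gather*}
G(\bd\psi):=\tfrac12(a_{\alpha\beta}(\bd\psi)-a_{\alpha\beta}),\qquad
R(\bd\psi):=(b_{\alpha\beta}(\bd\psi)-b_{\alpha\beta}),\\
Z(\bd\psi):=(G(\bd\psi),\eps R(\bd\psi)).
\end{gather*}
After division by $\eps$, Koiter's strain energy is $\int_\omega W_K(x,Z(\bd\psi))\dx$, where
\begin{align*}
W_K(x,Z)&:=\tfrac12a^{\alpha\beta\sigma\tau}\big(Z'_{\sigma\tau}Z'_{\alpha\beta}+\tfrac13Z''_{\sigma\tau}Z''_{\alpha\beta}\big)\sqrt a,\\
a^{\alpha\beta\sigma\tau}&:=\frac{4\lambda\mu}{\lambda+2\mu}a^{\alpha\beta}a^{\sigma\tau}+2\mu(a^{\alpha\sigma}a^{\beta\tau}+a^{\alpha\tau}a^{\beta\sigma}),
\end{align*}
and $\lambda\geqslant0$, $\mu>0$ are the Lam\'e constants. With this normalization, the loads of flexural order are those of size $\eps^2$. The function $W_K(x,\cdot)$ is a uniformly positive definite quadratic form, so that $W=W_K$ satisfies the assumptions of the following theorem.

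\begin{theorem}\label{main}
Let $\omega$ be a domain with $C^\infty$ boundary, let $\gamma_0$ be a union, possibly empty, of connected components of $\gamma$, and let $\bd\varphi\in C^\infty(\overline\omega;\R^3)$ be an immersion. Define $I:\V^\eps\to\R\cup\{+\infty\}$ by
\[
I(\bd\psi):=\int_\omega W(\eps,x,Z(\bd\psi))\dx-\int_\omega\bd f\cdot\bd\psi\dx,
\]
where $W:[0,1]\times\overline\omega\times(\mathbb S\times\mathbb S)\to[0,+\infty]$ is a Borel function with the following properties, for some $c_0>0$:

\textnormal{(a)} Coerciveness: $W(\eps,x,Z)\geqslant c_0\Theta(Z)$.

\textnormal{(b)} Natural state: $W(\eps,x,0)=0$, and $W$ is of class $C^\infty$ on the set where $\eps\leqslant c_0$ and $|Z|\leqslant c_0$.

\textnormal{(c)} Uncoupling at leading order: The Hessian $D_Z^2W(0,x,0)$ is block diagonal, with blocks $A'(x)$ and $A''(x)$ acting on $Z'$ and $Z''$.

Then, for all $\Lambda>0$, $r\in(0,c_0)$ and all integers $k\geqslant1$, there exists $\eps_0>0$ with the following property. If $0<\eps\leqslant\eps_0$ and
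\[
\|\bd f\|_{H^k(\omega)}\leqslant\Lambda\eps^2,\qquad\text{with }\int_\omega\bd f\dx=\bd0\text{ when }\gamma_0=\emptyset,
\]
there exists $\bd\eta\in\V^\eps$ such that
\[
I(\bd\eta)=\inf_{\bd\psi\in\V^\eps}I(\bd\psi).
\]
Moreover, every minimizer $\bd\eta$ is an immersion of $\overline\omega$, both $\bd\eta$ and $\bd n:=\bd a_3(\bd\eta)$ belong to $H^{k+2}(\omega;\R^3)$, and $|Z(\bd\eta)|\leqslant r$ in $\overline\omega$. With $(T,M):=D_ZW(\eps,x,Z(\bd\eta))$, the equilibrium equations
\begin{equation}\label{EL}
\int_\omega\big\{T^{\alpha\beta}\partial_\alpha\bd\eta\cdot\partial_\beta\bd\zeta+\eps M^{\alpha\beta}(\partial_{\alpha\beta}\bd\zeta-\Gamma^\sigma_{\alpha\beta}(\bd\eta)\partial_\sigma\bd\zeta)\cdot\bd n\big\}\dx=\int_\omega\bd f\cdot\bd\zeta\dx
\end{equation}
hold for all $\bd\zeta\in H^2(\omega;\R^3)$ such that $\bd\zeta=\bd0$ and $\bd n\cdot\nabla\bd\zeta=0$ on $\gamma_0$.
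\end{theorem}

\begin{proof}
Throughout, $\eps$ is small; in particular $\bd\varphi\in\V^\eps$. We often omit the arguments $\eps$ and $x$ of $W$. By (a) and (b), $D_ZW(0)=0$ and $D_Z^2W(0)\geqslant2c_0$. The constants in parts (i)--(vii) depend only on $\omega$, $\bd\varphi$, $W$ and the number of derivatives involved.
\medskip

(i) \emph{There exists $r_0>0$ such that, if $|Z_0|\leqslant r_0$, then for all $Z$}
\begin{equation}\label{convex}
W(Z)\geqslant W(Z_0)+D_ZW(Z_0)\cdot(Z-Z_0)+c\,\Theta(Z-Z_0).
\end{equation}
\emph{Moreover, if $\bd\psi,\bd\eta\in\V^\eps$, then at almost every point where $|Z(\bd\eta)|\leqslant r_0$ there is a rotation $\bd Q$ such that $\bd Q\bd a_3(\bd\eta)=\bd a_3(\bd\psi)$ and}
\begin{equation}\label{point}
|\nabla\bd\psi-\bd Q\nabla\bd\eta|^2+\eps^2|\nabla\bd a_3(\bd\psi)-\bd Q\nabla\bd a_3(\bd\eta)|^2\leqslant C\,\Theta(Z(\bd\psi)-Z(\bd\eta)).
\end{equation}

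Choose $r_1\leqslant\min\{c_0,1\}$ such that $D^2_ZW\geqslant c_0$ for $|Z|\leqslant r_1$. Then \eqref{convex} holds for $|Z_0|,|Z|\leqslant r_1$. If $|Z|>r_1$, we have $W(Z)\geqslant c_0r_1|Z|$, whereas the first two terms on the right of \eqref{convex} are bounded by $Cr_0|Z|$. This proves \eqref{convex} for $r_0$ small.

Let $U:=(a_{\alpha\beta}(\bd\psi))^{1/2}$ and write $(\nabla\bd\psi\,|\,\bd a_3(\bd\psi))=\bd Q_{\bd\psi}\,\mathrm{diag}(U,1)$ with $\bd Q_{\bd\psi}\in SO(3)$. The matrices $\bd Q_{\bd\psi}^{\mathrm T}\nabla\bd\psi$ and $\eps\bd Q_{\bd\psi}^{\mathrm T}\nabla\bd a_3(\bd\psi)$ have a zero third row, and their upper blocks are $U$ and $-\eps U^{-1}(b_{\alpha\beta}(\bd\psi))$. These are Lipschitz functions of $Z(\bd\psi)$ for $|Z(\bd\psi)|\leqslant2r_0$, if $r_0$ is small. In that range \eqref{point} thus holds with $\bd Q:=\bd Q_{\bd\psi}\bd Q_{\bd\eta}^{\mathrm T}$. If $|Z(\bd\psi)|>2r_0$, then by \eqref{normal} the left side of \eqref{point} is at most $C(1+|\nabla\bd\psi|^2)\leqslant C|Z(\bd\psi)|$, while $\Theta(Z(\bd\psi)-Z(\bd\eta))\geqslant r_0|Z(\bd\psi)|/2$.
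\medskip

(ii) \emph{We take $\eps$ as the unit of length and prove a local nonlinear Korn inequality.}

Until the end of part (vii), we work on $\Omega:=\eps^{-1}\omega$, with $\Sigma_0:=\eps^{-1}\gamma_0$. We replace each deformation $\bd\psi(x)$, including $\bd\varphi$, by $\eps^{-1}\bd\psi(\eps x)$, the load by $\eps\bd f(\eps x)$, and $W$ by $W(\eps,\eps x,Z)$, and we keep the same names. The values of $\nabla\bd\psi$, $\bd a_3(\bd\psi)$ and $Z(\bd\psi)$ are unchanged, $I$ is divided by $\eps^2$, and $\|\bd f\|_{H^k}$ does not increase. Now $Z=(G,R)$, and the explicit factors $\eps$ disappear from \eqref{EL}, from \eqref{point} and from the definition of $\V^\eps$. The curvature of $\partial\Omega$ and all the derivatives of $\nabla\bd\varphi$ are $O(\eps)$.

We call \emph{cell} a set $\Omega\cap B(x,s)$ with $x\in\overline\Omega$ and $1\leqslant s\leqslant6$. A cell is star-shaped with respect to a disc of radius $s/4$. Hence the cells are uniformly bi-Lipschitz equivalent to a disc, and the Poincar\'e, trace, Sobolev and Korn inequalities hold on them with uniform constants. We use the norms
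\[
[v]_m:=\sup_{x\in\overline\Omega}\|v\|_{H^m(\Omega\cap B(x,1))},
\]
for which $\|v\|_{L^\infty}\leqslant C[v]_2$ and $[vv']_m\leqslant C[v]_{\max\{m,2\}}[v']_m$.

Let $\bd\psi,\bd\eta\in\V^\eps$ have normals $\bd d,\bd n$. Assume that $\bd\eta$ and $\bd n$ are of class $C^1$ and that, on a cell $D$, the quantities $|Z(\bd\eta)|$, $|\nabla\bd n|$ and the oscillation of $\nabla\bd\eta$ are at most a small constant $\delta_1$. Let $\mathcal E^2:=\int_D\Theta(Z(\bd\psi)-Z(\bd\eta))\dx$. We claim that there are constants $\bd Q\in SO(3)$ and $\bd y\in\R^3$ such that
\begin{equation}\label{korn1}
\|\bd\psi-\bd Q\bd\eta-\bd y\|_{H^1(D)}+\|\bd d-\bd Q\bd n\|_{H^1(D)}\leqslant C\mathcal E,
\end{equation}
and that
\begin{equation}\label{korn2}
\|\bd\psi-\bd\eta\|_{H^1(D)}+\|\bd d-\bd n\|_{H^1(D)}\leqslant C\big(\mathcal E+\|\bd\psi-\bd\eta\|_{L^2(D)}\big).
\end{equation}

We use the rigidity estimate \cite[Theorem 3.1]{FJM02}: on a bounded Lipschitz domain $\mathcal O\subset\R^3$, every $\bd u\in H^1(\mathcal O;\R^3)$ satisfies
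\[
\min_{\bd Q\in SO(3)}\|\nabla\bd u-\bd Q\|_{L^2(\mathcal O)}\leqslant C\|\mathrm{dist}(\nabla\bd u,SO(3))\|_{L^2(\mathcal O)}.
\]
The constant is uniform over uniformly bi-Lipschitz equivalent domains \cite[Theorem 6]{FJM06}. On $D\times(0,1)$, let $\bd\Phi:=\bd\eta+z\bd n$ and $\bd\Psi:=\bd\psi+z\bd d$. The gradient of $\bd\Phi$ is within $C\delta_1$ of a constant matrix which is bounded together with its inverse, so $\bd\Phi$ is uniformly bi-Lipschitz. By \eqref{point}, the rigidity estimate applied to $\bd\Psi\circ\bd\Phi^{-1}$ gives $\|\nabla\bd\Psi-\bd Q\nabla\bd\Phi\|_{L^2}\leqslant C\mathcal E$. Since $\nabla\bd\Psi-\bd Q\nabla\bd\Phi$ is affine in $z$, this and the Poincar\'e inequality give \eqref{korn1}. In particular,
\[
\|(\bd Q-\bd I)\bd\eta+\bd y\|_{L^2(D)}\leqslant C\mathcal E+\|\bd\psi-\bd\eta\|_{L^2(D)}.
\]
The left side is at least $(c-C\delta_1)|\bd Q-\bd I|$, because $\nabla\bd\eta$ is close to a constant matrix of rank two and a rotation is determined by its restriction to a plane. This proves \eqref{korn2}.
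\medskip

(iii) \emph{For each $\bd\psi\in\V^\eps$, there exists $\ob\psi\in C^\infty(\overline\Omega;\R^3)$, equal to $\bd\varphi$ near $\Sigma_0$, such that}
\begin{equation}\label{global}
\|\bd\psi-\ob\psi\|^2_{H^1(\Omega)}+\|\nabla^2\ob\psi\|^2_{L^2(\Omega)}\leqslant C\Big(1+\int_\Omega W(Z(\bd\psi))\dx\Big).
\end{equation}
\emph{If in addition $\delta$ is small, $\eps\leqslant\delta$ and}
\begin{equation}\label{local}
\int_{\Omega\cap B(x,1)}W(Z(\bd\psi))\dx\leqslant\delta^2\quad\text{for all }x\in\overline\Omega,
\end{equation}
\emph{then $\ob\psi$ is an immersion and, for every $m$,}
\begin{equation}\label{base}
[\bd\psi-\ob\psi]_1+[Z(\ob\psi)]_m+[\nabla^2\ob\psi]_m\leqslant C_m\delta.
\end{equation}

Let $(x_i)$ be a maximal family of points of $\overline\Omega$ at mutual distances at least $1$. Let $(\chi_i)$ be a partition of unity on $\overline\Omega$, with $\chi_i$ supported in $B(x_i,2)$ and with uniformly bounded derivatives. Set $D_i:=\Omega\cap B(x_i,6)$ and $\mathcal E_i^2:=\int_{D_i}W(Z(\bd\psi))\dx$. By \eqref{korn1} with $\bd\eta=\bd\varphi$, there is $\bd\rho_i=\bd Q_i\bd\varphi+\bd y_i$ such that
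\[
\|\bd\psi-\bd\rho_i\|_{H^1(D_i)}+\|\bd a_3(\bd\psi)-\bd Q_i\bd a_3\|_{H^1(D_i)}\leqslant C\mathcal E_i.
\]
If $B(x_i,3)$ meets $\Sigma_0$, then $\partial D_i$ contains an arc of $\Sigma_0$ of length one. By the boundary conditions, $\bd\rho_i-\bd\varphi$ and $(\bd Q_i-\bd I)\bd a_3$ have $L^2$ norms at most $C\mathcal E_i$ on this arc. The tangent to the image of the arc under $\bd\varphi$ and the normal $\bd a_3$ are orthogonal and are constant up to $O(\eps)$. Therefore $|\bd Q_i-\bd I|\leqslant C\mathcal E_i$ and $\|\bd\rho_i-\bd\varphi\|_{H^1(D_i)}\leqslant C\mathcal E_i$. For these indices we may, and do, take $\bd\rho_i=\bd\varphi$.

Let $\ob\psi:=\sum_i\chi_i\bd\rho_i$ and $D_i':=\Omega\cap B(x_i,2)$. If $|x_i-x_j|<4$, then $D'_i\subset D_i\cap D_j$, so $\|\bd\rho_i-\bd\rho_j\|_{H^1(D'_i)}\leqslant C(\mathcal E_i+\mathcal E_j)$. The same bound follows for $|\bd Q_i-\bd Q_j|$, and then for every $C^m$ norm of $\bd\rho_i-\bd\rho_j$ on $D'_i$. Hence
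\[
\|\bd\psi-\ob\psi\|_{H^1(D_i')}+\|\ob\psi-\bd\rho_i\|_{C^m(\overline{D_i'})}\leqslant C_m\sum_{|x_j-x_i|<4}\mathcal E_j.
\]
Since $Z(\bd\rho_i)=0$ and the derivatives of $\nabla\bd\rho_i$ are $O(\eps)$, we obtain \eqref{base}. Squaring and summing over $i$, we obtain \eqref{global}, because the area of $\Omega$ is $O(\eps^{-2})$.
\medskip

(iv) \emph{We solve a linear problem with estimates independent of $\eps$.}

Let $\mathcal T$ be the space of all $v=(v_1,v_2,v_3)\in(H^1\times H^1\times H^2)(\Omega)$ with $v=0$ and $\nabla v_3=0$ on $\Sigma_0$. For a collection of functions $Y=(P,M,m,p)$ and $v\in\mathcal T$, let
\[
\langle Y,v\rangle:=\int_\Omega\big\{P^{\alpha\beta}\partial_\beta v_\alpha+M^{\alpha\beta}\partial_{\alpha\beta}v_3+m^\alpha\partial_\alpha v_3+p^\alpha v_\alpha+p^3v_3\big\}\dx.
\]
For $1\leqslant j\leqslant k$ and $g=(g_1,g_2)$, let
\[
\|(g,Y)\|_j:=[g]_{j+1}+[\curl g]_{j+1}+[P]_{j+1}+[M]_{j+1}+[m]_j+[p]_j.
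\]
The unknown is $X=(u,w,\theta)$, with $u=(u_\alpha)$, $w$ scalar and $\theta=(\theta_\alpha)$. We set
\[
Y_0X:=\big(A'e(u),\,-A''e(\theta),\,0,\,(a^{\alpha\beta}u_\beta,w)\big).
\]
We claim that, if $\|(g,Y)\|_j<\infty$ and $g=0$ on $\Sigma_0$, there is a unique $X\in H^{j+2}(\Omega)$ vanishing on $\Sigma_0$ such that
\begin{equation}\label{linear}
\nabla w+\theta=g,\qquad\langle Y_0X,v\rangle=\langle Y,v\rangle\quad\text{for all }v\in\mathcal T,
\end{equation}
and that
\begin{equation}\label{linest}
[X]_{j+2}\leqslant C\|(g,Y)\|_j.
\end{equation}

We first find $w^0,\theta^0$ vanishing on $\Sigma_0$ such that
\[
\nabla w^0+\theta^0=g,\qquad[w^0]_{j+2}+[\theta^0]_{j+2}\leqslant C([g]_{j+1}+[\curl g]_{j+1}).
\]
Cover $\overline\Omega$ by patches of unit size with bounded overlap. Each patch is a disc or, in a boundary chart with uniform bounds, a half-disc; we regard $g$ and $\theta$ as differential forms. On a patch, extend $\curl g$ to a compactly supported function of $H^{j+1}(\R^2)$. The rotated gradient of its Newtonian potential is a field $\hat\theta\in H^{j+2}$ with $\curl\hat\theta=\curl g$. If the flat side of the patch lies in $\Sigma_0$, the trace theorem provides a function of $H^{j+3}$ whose gradient equals $\hat\theta$ on this side, and we subtract this gradient from $\hat\theta$. Then $g-\hat\theta=\nabla\hat w$ with $\hat w\in H^{j+2}$. On a side lying in $\Sigma_0$, the function $\hat w$ is constant, and we take this constant to be zero; on the other patches we take $\hat w$ with zero mean. With a partition of unity $(\hat\chi_i)$ subordinate to the patches, the fields $w^0:=\sum\hat\chi_i\hat w_i$ and $\theta^0:=\sum(\hat\chi_i\hat\theta_i-\hat w_i\nabla\hat\chi_i)$ have the required properties.

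Now write $w=w^0+w^1$ and $\theta=\theta^0-\nabla w^1$. Problem \eqref{linear} becomes $\mathcal B(\mathcal U,v)=\langle\tilde Y,v\rangle$ for $\mathcal U:=(u,w^1)\in\mathcal T$, where $\tilde Y:=Y-Y_0(0,w^0,\theta^0)$ and
\[
\mathcal B(\mathcal U,v):=\int_\Omega\big\{A'e(u)\cdot e(v_1,v_2)+a^{\alpha\beta}u_\alpha v_\beta+A''\nabla^2w^1\cdot\nabla^2v_3+w^1v_3\big\}\dx.
\]
Summing the Korn and interpolation inequalities over the cells shows that $\mathcal B$ is coercive on $\mathcal T$, uniformly in $\eps$. Thus $\mathcal U$ exists and is unique. Given $x_0\in\overline\Omega$ and $0<s\leqslant1$, let $\varpi(x):=\exp(-s(1+|x-x_0|^2)^{1/2})$. Its first and second derivatives are bounded by $Cs\varpi$, so that
\begin{align*}
|\mathcal B(\mathcal U,\varpi^2\mathcal U)-\mathcal B(\varpi\mathcal U,\varpi\mathcal U)|&\leqslant Cs\|\varpi\mathcal U\|_{\mathcal T}^2,\\
|\langle\tilde Y,\varpi^2\mathcal U\rangle|&\leqslant C_s[\tilde Y]_0\|\varpi\mathcal U\|_{\mathcal T}.
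\end{align*}
Fixing $s$ small and letting $x_0$ vary, we get $[u]_1+[w^1]_2\leqslant C\|(g,Y)\|_j$.

The equations for $u$ and $w^1$ are uncoupled coercive problems of orders two and four. Each boundary component carries either Dirichlet or natural conditions. We may therefore use the classical local estimates up to the boundary, obtained by difference quotients (see, e.g., \cite[Chapter 4]{Necas12}). For data $P,M\in H^{j+1}$ and $m,p\in H^j$, they bound the norm of $(u,w^1)$ in $H^{j+2}\times H^{j+3}$ on $\Omega\cap B(x,1)$ by its norm in $H^1\times H^2$ and by the norms of the data on $\Omega\cap B(x,2)$. The constants are uniform, since the coefficients and the charts have uniformly bounded derivatives. This proves \eqref{linest}.
\medskip

(v) \emph{Assume that $\delta$ is small, $\eps\leqslant\delta$, $\|\bd f\|_{H^k(\Omega)}\leqslant\delta$, and that $\bd\psi\in\V^\eps$ satisfies \eqref{local}. Let $\ob n:=\bd a_3(\ob\psi)$. Then there exists $\bd\eta\in\V^\eps$, with normal $\bd n$, such that}
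\begin{equation}\label{prox}
\int_\Omega\big\{T^{\alpha\beta}\partial_\alpha\bd\eta\cdot\partial_\beta\bd\zeta+M^{\alpha\beta}(\partial_{\alpha\beta}\bd\zeta-\Gamma^\sigma_{\alpha\beta}(\bd\eta)\partial_\sigma\bd\zeta)\cdot\bd n\big\}\dx=\int_\Omega(\bd f+\bd\psi-\bd\eta)\cdot\bd\zeta\dx
\end{equation}
\emph{for all $\bd\zeta$ as in \eqref{EL}, where $(T,M):=D_ZW(Z(\bd\eta))$. It satisfies}
\begin{equation}\label{gain}
[\bd\eta-\ob\psi]_{j+2}+[\bd n-\ob n]_{j+2}\leqslant C\delta
\end{equation}
\emph{for $j=1$, and for every $j\leqslant k$ such that $[\bd\psi-\ob\psi]_j\leqslant C\delta$.}

To avoid a loss of derivatives, we treat $\bd\eta$ and $\bd n$ as independent unknowns. Let $\ob a^\alpha:=a^{\alpha\beta}(\ob\psi)\partial_\beta\ob\psi$. To each $X=(u,w,\theta)$ vanishing on $\Sigma_0$, with $[X]_{j+2}$ small, we associate
\[
\bd\xi:=u_\alpha\ob a^\alpha+w\ob n,\quad\bd\vartheta:=\theta_\alpha\ob a^\alpha,\quad\bd\eta:=\ob\psi+\bd\xi,\quad\bd n:=\frac{\ob n+\bd\vartheta}{|\ob n+\bd\vartheta|}.
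\]
The constraint $\bd n\cdot\nabla\bd\eta=0$ is equivalent to
\begin{equation}\label{constraint}
\nabla w+\theta=g(X):=\bd\xi\cdot\nabla\ob n-\bd\vartheta\cdot\nabla\bd\xi.
\end{equation}
The field $g(X)$ vanishes on $\Sigma_0$, and its curl involves only first derivatives of $X$:
\[
\curl g(X)=\partial_1\bd\xi\cdot\partial_2\ob n-\partial_2\bd\xi\cdot\partial_1\ob n-\partial_1\bd\vartheta\cdot\partial_2\bd\xi+\partial_2\bd\vartheta\cdot\partial_1\bd\xi.
\]
Whether or not \eqref{constraint} holds, we define
\[
Z:=\big(G(\bd\eta),\,-\sym(\nabla\bd\eta^{\mathrm T}\nabla\bd n)-(b_{\alpha\beta})\big),\qquad(T,M):=D_ZW(Z).
\]
Let $\bd t^\alpha:=\ob a^\alpha-(\ob a^\alpha\cdot\bd n)\bd n$. The fields $\bd t^1,\bd t^2,\bd n$ form a basis of class $H^3$. Each test function in \eqref{prox} can thus be written $\bd\zeta=v_\alpha\bd t^\alpha+v_3\bd n$, and $v\in\mathcal T$. Differentiating $\bd n\cdot\bd\zeta=v_3$, we find
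\begin{align*}
\bd n\cdot\partial_\sigma\bd\zeta&=\partial_\sigma v_3-\partial_\sigma\bd n\cdot\bd\zeta,\\
\bd n\cdot\partial_{\alpha\beta}\bd\zeta&=\partial_{\alpha\beta}v_3-\partial_\alpha\bd n\cdot\partial_\beta\bd\zeta-\partial_\beta\bd n\cdot\partial_\alpha\bd\zeta-\partial_{\alpha\beta}\bd n\cdot\bd\zeta.
\end{align*}
Hence \eqref{prox} reads $\langle Y(X),v\rangle=0$, where $Y(X):=(P,M,m,p)$ is given by
\begin{align*}
\bd S^\beta&:=T^{\alpha\beta}\partial_\alpha\bd\eta-2M^{\alpha\beta}\partial_\alpha\bd n,&\bd h&:=\bd f+\bd\psi-\ob\psi,\\
\bd F&:=M^{\alpha\beta}(\Gamma^\sigma_{\alpha\beta}(\bd\eta)\partial_\sigma\bd n-\partial_{\alpha\beta}\bd n)+\bd\xi-\bd h,\\
P^{\alpha\beta}&:=\bd S^\beta\cdot\bd t^\alpha,&m^\sigma&:=\bd S^\sigma\cdot\bd n-M^{\alpha\beta}\Gamma^\sigma_{\alpha\beta}(\bd\eta),\\
p^\alpha&:=\bd S^\beta\cdot\partial_\beta\bd t^\alpha+\bd F\cdot\bd t^\alpha,&p^3&:=\bd S^\beta\cdot\partial_\beta\bd n+\bd F\cdot\bd n.
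\end{align*}
By assumption and \eqref{base}, $[\bd h]_j\leqslant C\delta$.

The quantities $g$, $\curl g$, $P$ and $M$ are smooth functions of $(x,X,\nabla X)$. The quantities $m$ and $p$ are affine in $(\nabla^2X,\bd h)$, with coefficients of the same kind. All these functions have uniformly bounded derivatives. As $j+1\geqslant2$, the map
\[
\mathcal N(X):=\big(g(X),\,Y_0X-Y(X)\big)
\]
is therefore of class $C^2$ on a fixed ball for the norm $[\,\cdot\,]_{j+2}$, with values in the space normed by $\|\cdot\|_j$, and its second derivative is uniformly bounded.

At $X=0$, the fields $Z$, $T$, $M$, $\nabla^2\bd\eta$, $\nabla\bd n$ and $\nabla\bd t^\alpha$ are $O(\delta)$ together with their derivatives, by \eqref{base}. We also have $\partial_\alpha\bd\eta\cdot\bd n=0$ and $\bd t^\alpha=\ob a^\alpha$. Up to terms whose coefficients are $O(\delta)$, the linearization of $Z$ at $X=0$ is $(e(u),-e(\theta))$. By (c) and $\eps\leqslant\delta$, that of $(T,M)$ is $(A'e(u),-A''e(\theta))$, and that of $Y$ is thus $Y_0$. Consequently $\mathcal N(0)$ and $D\mathcal N(0)$ have norms at most $C\delta$, and $\mathcal N$ has Lipschitz constant at most $C(\delta+s)$ on the ball of radius $s$.

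By \eqref{linest}, the map which sends $X$ to the solution of \eqref{linear} with data $\mathcal N(X)$ is a contraction of a ball of small fixed radius, provided that $\delta$ is small. Its fixed point satisfies $[X]_{j+2}\leqslant C\delta$, as well as \eqref{constraint} and \eqref{prox}. By uniqueness in the ball corresponding to $j=1$, the fixed point does not depend on $j$. The vector $\bd n$ is normal to $\bd\eta$ and close to $\ob n$, so $\bd n=\bd a_3(\bd\eta)$. The boundary conditions hold and $|\kappa_\alpha(\bd\eta)|\leqslant C\delta$, so $\bd\eta\in\V^\eps$. We record that
\begin{equation}\label{smallstress}
[Z(\bd\eta)]_2+[T]_2+[M]_2+[\nabla\bd n]_2+[\nabla^2\bd\eta]_1\leqslant C\delta,
\end{equation}
and that the oscillation of $\nabla\bd\eta$ on each cell is at most $C\delta$.
\medskip

(vi) \emph{With $\bd\psi$ and $\bd\eta$ as in part \textnormal{(v)}, define, for $\bd\zeta,\bd\mu\in H^1(\Omega;\R^3)$ vanishing on $\Sigma_0$,}
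\begin{align*}
\ell(\bd\zeta,\bd\mu):=\int_\Omega\big\{T^{\alpha\beta}\partial_\alpha\bd\eta\cdot\partial_\beta\bd\zeta&-M^{\alpha\beta}(\partial_\alpha\bd\zeta\cdot\partial_\beta\bd n+\partial_\alpha\bd\eta\cdot\partial_\beta\bd\mu)\\
&-(\bd f+\bd\psi-\bd\eta)\cdot\bd\zeta\big\}\dx.
\end{align*}
\emph{Then, for $\bd\zeta=\bd\psi-\bd\eta$ and $\bd\mu=\bd a_3(\bd\psi)-\bd n$,}
\begin{equation}\label{second}
|\ell(\bd\zeta,\bd\mu)|\leqslant C\delta\big(\|\bd\zeta\|^2_{H^1(\Omega)}+\|\bd\mu\|^2_{H^1(\Omega)}\big).
\end{equation}

Let $\nu$ and $\mathsf t$ be the outer unit normal and the positively oriented unit tangent to $\partial\Omega$, extended to $\overline\Omega$ with uniformly bounded derivatives. For $v=(0,0,v_3)\in\mathcal T$ with $v_3=0$ on $\partial\Omega$, the equation $\langle Y(X),v\rangle=0$ gives
\[
\int_{\partial\Omega}(M\nu\cdot\nu)\,\partial_\nu v_3+\int_\Omega\big\{(m^\alpha-\partial_\beta M^{\alpha\beta})\partial_\alpha v_3+p^3v_3\big\}\dx=0.
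\]
We can let $v_3$ tend to zero in $H^1$ while keeping $\partial_\nu v_3$ equal to any given smooth function on $\partial\Omega\setminus\Sigma_0$. Hence
\begin{equation}\label{natural}
M\nu=\pi\,\mathsf t\ \text{ on }\partial\Omega\setminus\Sigma_0,\qquad\text{where }\pi:=M\nu\cdot\mathsf t\ \text{ in }\Omega.
\end{equation}

Suppose first that $\bd\zeta$ and $\bd\mu$ are smooth and vanish near $\Sigma_0$, and let $s_\alpha:=\bd n\cdot\partial_\alpha\bd\zeta+\bd\mu\cdot\partial_\alpha\bd\eta$. The Gauss formula $\partial_{\alpha\beta}\bd\eta=\Gamma^\sigma_{\alpha\beta}(\bd\eta)\partial_\sigma\bd\eta+b_{\alpha\beta}(\bd\eta)\bd n$ yields
\begin{align*}
\partial_\beta s_\alpha-\Gamma^\sigma_{\alpha\beta}(\bd\eta)s_\sigma={}&(\partial_{\alpha\beta}\bd\zeta-\Gamma^\sigma_{\alpha\beta}(\bd\eta)\partial_\sigma\bd\zeta)\cdot\bd n\\
&+\partial_\alpha\bd\zeta\cdot\partial_\beta\bd n+\partial_\alpha\bd\eta\cdot\partial_\beta\bd\mu+b_{\alpha\beta}(\bd\eta)\,\bd n\cdot\bd\mu.
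\end{align*}
Together with \eqref{prox}, this gives
\[
\ell(\bd\zeta,\bd\mu)=\int_\Omega M^{\alpha\beta}\big\{-\partial_\beta s_\alpha+\Gamma^\sigma_{\alpha\beta}(\bd\eta)s_\sigma+b_{\alpha\beta}(\bd\eta)\,\bd n\cdot\bd\mu\big\}\dx.
\]
We integrate the first term by parts. By \eqref{natural}, the boundary term is $-\int_{\partial\Omega}\pi\,s\cdot\mathsf t=-\int_\Omega\curl(\pi s)\dx$. Therefore
\begin{equation}\label{multiplier}
\ell(\bd\zeta,\bd\mu)=\int_\Omega\big\{q^\alpha s_\alpha-\pi\curl s+M^{\alpha\beta}b_{\alpha\beta}(\bd\eta)\,\bd n\cdot\bd\mu\big\}\dx,
\end{equation}
where $q^\sigma:=\partial_\beta M^{\sigma\beta}+M^{\alpha\beta}\Gamma^\sigma_{\alpha\beta}(\bd\eta)+(\partial_2\pi,-\partial_1\pi)^\sigma$. By \eqref{smallstress}, we have $[q]_1+[\pi]_2\leqslant C\delta$. Since
\[
\curl s=\partial_1\bd n\cdot\partial_2\bd\zeta-\partial_2\bd n\cdot\partial_1\bd\zeta+\partial_1\bd\mu\cdot\partial_2\bd\eta-\partial_2\bd\mu\cdot\partial_1\bd\eta,
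\]
both sides of \eqref{multiplier} are continuous for the $H^1$ norm of $(\bd\zeta,\bd\mu)$. By density, \eqref{multiplier} holds for all $\bd\zeta,\bd\mu\in H^1$ vanishing on $\Sigma_0$.

Now take $\bd\zeta=\bd\psi-\bd\eta$ and $\bd\mu=\bd a_3(\bd\psi)-\bd n$. Both $\bd n$ and $\bd n+\bd\mu$ are unit normals, and both second fundamental forms are symmetric. Hence
\[
s_\alpha=-\bd\mu\cdot\partial_\alpha\bd\zeta,\qquad\curl s=\partial_2\bd\mu\cdot\partial_1\bd\zeta-\partial_1\bd\mu\cdot\partial_2\bd\zeta,\qquad\bd n\cdot\bd\mu=-\tfrac12|\bd\mu|^2.
\]
On each cell, we bound $\int|q||\bd\mu||\nabla\bd\zeta|$ by $\|q\|_{L^4}\|\bd\mu\|_{L^4}\|\nabla\bd\zeta\|_{L^2}$ and use $H^1\subset L^4$. The other two coefficients in \eqref{multiplier} are $O(\delta)$ in $L^\infty$. Summing over a covering by cells with bounded overlap gives \eqref{second}.
\medskip

(vii) \emph{Under the assumptions of part \textnormal{(v)}, and for $\delta$ small,}
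\begin{equation}\label{descent}
I(\bd\psi)\geqslant I(\bd\eta)+c\|\bd\psi-\bd\eta\|^2_{H^1(\Omega)}.
\end{equation}

Let $\bd\zeta,\bd\mu$ be as in \eqref{second}, and set
\[
\mathcal D:=\|\bd\zeta\|^2_{H^1(\Omega)}+\|\bd\mu\|^2_{H^1(\Omega)},\qquad\mathcal F:=\int_\Omega\Theta(Z(\bd\psi)-Z(\bd\eta))\dx.
\]
We have the exact expansions
\begin{equation}\label{expand}
\begin{aligned}
G(\bd\psi)-G(\bd\eta)&=\sym(\nabla\bd\eta^{\mathrm T}\nabla\bd\zeta)+\tfrac12\nabla\bd\zeta^{\mathrm T}\nabla\bd\zeta,\\
R(\bd\psi)-R(\bd\eta)&=-\sym(\nabla\bd\zeta^{\mathrm T}\nabla\bd n+\nabla\bd\eta^{\mathrm T}\nabla\bd\mu+\nabla\bd\zeta^{\mathrm T}\nabla\bd\mu).
\end{aligned}
\end{equation}
Using \eqref{convex} with $Z_0=Z(\bd\eta)$, and then \eqref{smallstress} and \eqref{second}, we obtain
\begin{align*}
I(\bd\psi)-I(\bd\eta)&\geqslant c\mathcal F+\ell(\bd\zeta,\bd\mu)+\int_\Omega|\bd\zeta|^2\dx\\
&\qquad+\int_\Omega\big\{\tfrac12T^{\alpha\beta}\partial_\alpha\bd\zeta\cdot\partial_\beta\bd\zeta-M^{\alpha\beta}\partial_\alpha\bd\zeta\cdot\partial_\beta\bd\mu\big\}\dx\\
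&\geqslant c\mathcal F+\|\bd\zeta\|^2_{L^2(\Omega)}-C\delta\mathcal D.
\end{align*}
Summing the squares of \eqref{korn2} over the cells gives $\mathcal D\leqslant C(\mathcal F+\|\bd\zeta\|^2_{L^2(\Omega)})$. This proves \eqref{descent}.
\medskip

(viii) \emph{We return to the original variables. For each $\delta>0$, if $\eps$ is small enough and $\bd f$ is as in the theorem, then $\inf I$ is finite and every $\bd\psi\in\V^\eps$ with $I(\bd\psi)\leqslant\inf I+\eps^3$ satisfies}
\begin{equation}\label{noconc}
\int_{\omega\cap B(x,\eps)}W(Z(\bd\psi))\dx\leqslant\delta^2\eps^2\quad\text{for all }x\in\overline\omega.
\end{equation}

Note that \eqref{noconc} is condition \eqref{local}. In this part, the constants may depend on $\Lambda$. Write $E(\bd\psi):=\int_\omega W(Z(\bd\psi))\dx$. By \eqref{point} with $\bd\eta=\bd\varphi$,
\begin{equation}\label{apriori}
\|\nabla\bd\psi\|_{L^2}^2\leqslant C(1+E(\bd\psi)),\qquad\|\nabla\bd a_3(\bd\psi)\|_{L^2}^2\leqslant C(1+\eps^{-2}E(\bd\psi)).
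\end{equation}
The Poincar\'e inequality then gives
\[
I(\bd\psi)-I(\bd\varphi)\geqslant E(\bd\psi)-C\eps^2(1+E(\bd\psi))^{1/2}.
\]
Thus $\inf I$ is finite, and $I(\bd\psi)\leqslant\inf I+\eps^3$ implies $E(\bd\psi)\leqslant C\eps^2$.

Suppose that \eqref{noconc} fails along a sequence $\eps\to0$, for loads $\bd f^\eps$, deformations $\bd\psi^\eps$ and points $x^\eps$. We pass to subsequences without relabeling. We may assume that $x^\eps\to x^0$ and, if $\gamma_0=\emptyset$, that $\bd\psi^\eps$ has zero mean. In the original variables, \eqref{global} gives
\[
\|\bd\psi^\eps-\ob\psi{}^\eps\|_{H^1(\omega)}\leqslant C\eps,\qquad\|\nabla^2\ob\psi{}^\eps\|_{L^2(\omega)}\leqslant C.
\]
Hence $\bd\psi^\eps\to\bd\psi^0$ in $H^1$, and the limit belongs to
\[
\V^0:=\{\bd\psi\in H^2(\omega;\R^3);\ G(\bd\psi)=0,\ \bd\psi=\bd\varphi\text{ and }\nabla\bd\psi=\nabla\bd\varphi\text{ on }\gamma_0\}.
\]
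By \eqref{apriori}, $\bd a_3(\bd\psi^\eps)\rightharpoonup\bd a_3(\bd\psi^0)$ in $H^1$.

Let $w^0:=\frac12A''R(\bd\psi^0)\cdot R(\bd\psi^0)\in L^1(\omega)$. Near $Z=0$, we have
\begin{equation}\label{taylor}
W(\eps,x,Z)=\tfrac12\big(1+O(\eps+|Z|)\big)\big(A'Z'\cdot Z'+A''Z''\cdot Z''\big).
\end{equation}
By (a), the set $\omega^\eps:=\{|Z(\bd\psi^\eps)|\leqslant\eps^{1/2}\}$ has a complement of area at most $C\eps$. Thus $1_{\omega^\eps}\nabla\bd\psi^\eps\to\nabla\bd\psi^0$ in $L^2$, and so $1_{\omega^\eps}R(\bd\psi^\eps)\rightharpoonup R(\bd\psi^0)$ in $L^1$. By \eqref{taylor} and convexity, for every measurable $\mathcal A\subset\omega$,
\begin{equation}\label{liminf}
\liminf_{\eps\to0}\eps^{-2}\int_{\mathcal A}W(Z(\bd\psi^\eps))\dx\geqslant\int_{\mathcal A}w^0\dx.
\end{equation}

We next construct a competitor. Extend $\bd\psi^0-\bd\varphi$ to a field $\bd y\in H^2(\R^2;\R^3)$. Let $\chi^\eps$ be a cutoff function at scale $\eps$, equal to $0$ within distance $2\eps$ of $\gamma_0$ and to $1$ beyond distance $3\eps$. As $\bd y$ and $\nabla\bd y$ vanish on $\gamma_0$, the Poincar\'e inequality across this strip shows that $\chi^\eps\bd y-\bd y$ is $o(1)$ in $H^2$ and $o(\eps)$ in $H^1$. Let $\varrho^\eps$ be an even mollifier supported in $B(0,\eps)$. By the Fourier transform and dominated convergence, $\varrho^\eps*\bd y-\bd y$ is also $o(1)$ in $H^2$ and $o(\eps)$ in $H^1$. The smooth map $\hat{\bd\psi}{}^\eps:=\bd\varphi+\varrho^\eps*(\chi^\eps\bd y)$ thus equals $\bd\varphi$ near $\gamma_0$ and satisfies
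\begin{gather*}
\|\hat{\bd\psi}{}^\eps-\bd\psi^0\|_{H^2}\to0,\qquad\|\hat{\bd\psi}{}^\eps-\bd\psi^0\|_{H^1}=o(\eps),\\
\eps\|\nabla^2\hat{\bd\psi}{}^\eps\|_{L^\infty}\leqslant C\eps+C\sup_x\|\nabla^2(\chi^\eps\bd y)\|_{L^2(B(x,\eps))}\to0.
\end{gather*}
By the second relation, each set $\omega\cap B(x,\eps)$ contains a point where $G(\bd\psi^0)=0$ and $|\nabla\hat{\bd\psi}{}^\eps-\nabla\bd\psi^0|=o(1)$, uniformly in $x$. By the third, $G(\hat{\bd\psi}{}^\eps)\to0$ uniformly, and then $\eps R(\hat{\bd\psi}{}^\eps)\to0$ uniformly. In particular $\hat{\bd\psi}{}^\eps\in\V^\eps$. Furthermore $\|G(\hat{\bd\psi}{}^\eps)\|_{L^2}=o(\eps)$ and $R(\hat{\bd\psi}{}^\eps)\to R(\bd\psi^0)$ in $L^2$. It follows from \eqref{taylor} that $\eps^{-2}E(\hat{\bd\psi}{}^\eps)\to\int_\omega w^0\dx$.

Now $I(\bd\psi^\eps)\leqslant I(\hat{\bd\psi}{}^\eps)+\eps^3$ and $\int_\omega\bd f^\eps\cdot(\bd\psi^\eps-\hat{\bd\psi}{}^\eps)\dx=o(\eps^2)$. Hence $\limsup\eps^{-2}E(\bd\psi^\eps)\leqslant\int_\omega w^0\dx$. Subtracting \eqref{liminf} with $\mathcal A=\omega\setminus B(x^0,s)$, we find
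\[
\delta^2\leqslant\limsup_{\eps\to0}\eps^{-2}\int_{\omega\cap B(x^0,s)}W(Z(\bd\psi^\eps))\dx\leqslant\int_{\omega\cap B(x^0,s)}w^0\dx
\]
for every $s>0$. Letting $s\to0$ gives a contradiction.
\medskip

(ix) \emph{Minimizers exist and are regular.}

Fix $\delta$ so small that parts (iii)--(vii) apply and that \eqref{smallstress} implies $|Z(\bd\eta)|\leqslant r$. Then choose $\eps_0\leqslant\delta$ such that $\Lambda\eps_0^2\leqslant\delta$ and \eqref{noconc} holds for $\eps\leqslant\eps_0$. From now on, $\eps\leqslant\eps_0$ is fixed.

Let $(\bd\psi^i)$ be an infimizing sequence with $I(\bd\psi^i)\leqslant\inf I+\eps^3$. By parts (viii), (v) and (vii), there are $\bd\eta^i\in\V^\eps$ which satisfy \eqref{smallstress} and $I(\bd\eta^i)\leqslant I(\bd\psi^i)$. After a translation if $\gamma_0=\emptyset$, the sequence $(\bd\eta^i,\bd a_3(\bd\eta^i))$ is bounded in $H^3(\omega)$. A subsequence converges in $C^1(\overline\omega)$. Since $|Z(\bd\eta^i)|\leqslant C\delta$, its limit is of the form $(\bd\eta,\bd a_3(\bd\eta))$ with $\bd\eta\in\V^\eps$, and $Z(\bd\eta^i)\to Z(\bd\eta)$ uniformly within the set where $W$ is continuous. Therefore $I(\bd\eta)=\inf I$.

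Finally, let $\bd\psi$ be any minimizer. It satisfies \eqref{noconc}, so part (v) associates with it a deformation $\bd\eta$, and \eqref{descent} forces $\bd\psi=\bd\eta$. Then \eqref{prox} is \eqref{EL}. In the rescaled variables, \eqref{gain} now shows that $[\bd\psi-\ob\psi]_j\leqslant C\delta$ implies $[\bd\psi-\ob\psi]_{j+2}\leqslant C\delta$. After finitely many steps, \eqref{gain} holds with $j=k$.
\end{proof}

For $k\geqslant4$, the minimizers are of class $C^4$ up to the boundary and are classical solutions of the equilibrium equations. Their principal curvatures are $o(1/\eps)$, so the constraints which define $\V^\eps$ are not active.

The displacements allowed by Theorem~\ref{main} are large. Take $\bd f=\eps^2\bd f^0$. The competitor of part (viii) can be built from any element of $\V^0$. Hence the cluster points of the minimizers as $\eps\to0$ minimize the flexural energy
\[
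\int_\omega\big\{\tfrac12A''R(\bd\psi)\cdot R(\bd\psi)-\bd f^0\cdot\bd\psi\big\}\dx
\]
over $\V^0$. Whenever $\bd\varphi$ does not minimize this energy, the displacements do not tend to zero.

The scaling of the load is used only in part (viii). The conclusions therefore hold for all small loads such that $\inf I$ is finite and almost minimizers satisfy \eqref{noconc}. For a plate $\bd\varphi(x)=(x_1,x_2,0)$ with $\gamma_0=\gamma$, for example, we have
\[
\|\nabla\bd\psi-\nabla\bd\varphi\|^2_{L^2}=2\int_\omega\mathrm{tr}\,G(\bd\psi)\dx\leqslant C\big(E(\bd\psi)^{1/2}+E(\bd\psi)\big).
\]
Almost minimizers then satisfy $E(\bd\psi)\leqslant C(\eps^3+\|\bd f\|_{L^2}^{4/3})$, and the theorem holds for $\|\bd f\|_{H^k}\leqslant c\,\eps^{3/2}$.

\section{Koiter's energy for $\boldsymbol{G^1}$ shells}
\label{Small}

In this section, $\omega$ is any domain and the shell has only the $G^1$ regularity considered in \cite{Anicic18}:
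\[
\bd\varphi\in W^{1,\infty}(\omega;\R^3),\qquad\operatorname*{ess\,inf}_\omega a>0,\qquad\bd a_3\in W^{1,\infty}(\omega;\R^3).
\]
The set $\V^\eps$ and the function $W_K$ are defined as before. The principal stretches $s_1(\bd\psi)\leqslant s_2(\bd\psi)$ are the singular values of $\nabla\bd\psi\,(a_{\alpha\beta})^{-1/2}$. Koiter's model is derived under the hypotheses that the stretches are close to one and that the thickness is small compared with the radii of curvature. These hypotheses define the set
\[
\V^\eps_\delta:=\{\bd\psi\in\V^\eps;\ |s_\alpha(\bd\psi)-1|\leqslant\delta\text{ and }\eps|\kappa_\alpha(\bd\psi)|\leqslant\delta\text{ a.e. in }\omega\}.
\]
They place no smallness restriction on displacements or rotations.

\begin{theorem}\label{smallstrain}
There exists $\delta_0\in(0,1)$, depending only on $\lambda$, $\mu$, $\|\nabla\bd\varphi\|_{L^\infty}$ and $\operatorname{ess\,inf}a$, with the following property. Let $0<\delta\leqslant\delta_0$ and let $\eps>0$ satisfy $\eps|\kappa_\alpha|\leqslant\delta$ a.e. in $\omega$. Let $\gamma_0$ be a non-empty relatively open subset of $\gamma$, and let $L$ be a continuous linear form on $(W^{1,p}(\omega;\R^3))^2$ for some $1\leqslant p<\infty$. Then the functional
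\[
I_K(\bd\psi):=\int_\omega W_K(x,Z(\bd\psi))\dx-L(\bd\psi,\bd a_3(\bd\psi))
\]
attains its infimum on $\V^\eps_\delta$.
\end{theorem}

\begin{proof}
The set $\V^\eps_\delta$ contains $\bd\varphi$. Its elements and their normals are bounded in $W^{1,\infty}$, and they satisfy $|Z(\bd\psi)|\leqslant C\delta$. We may thus take an infimizing sequence $(\bd\psi^i)$ such that $\bd\psi^i\to\bd\eta$ and $\bd d^i:=\bd a_3(\bd\psi^i)\to\bd n$, uniformly and weakly-$*$ in $W^{1,\infty}$.
\medskip

(i) \emph{The limit $\bd\eta$ belongs to $\V^\eps_\delta$ and $\bd n=\bd a_3(\bd\eta)$.}

The boundary conditions and the relations $|\bd n|=1$ and $\bd n\cdot\nabla\bd\eta=0$ pass to the limit. The expression $\partial_1\bd y\wedge\partial_2\bd y'+\partial_1\bd y'\wedge\partial_2\bd y$ is a divergence, and is sequentially weakly-$*$ continuous on $W^{1,\infty}$. Hence, weakly-$*$ in $L^\infty$,
\[
s_1(\bd\psi^i)s_2(\bd\psi^i)=\frac{\bd d^i\cdot(\partial_1\bd\psi^i\wedge\partial_2\bd\psi^i)}{\sqrt a}\rightharpoonup J:=\frac{\bd n\cdot(\partial_1\bd\eta\wedge\partial_2\bd\eta)}{\sqrt a}.
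\]
Since $s_2$ is a convex function of the gradient, we obtain
\[
J\geqslant(1-\delta)^2,\qquad s_2(\bd\eta)\leqslant1+\delta,\qquad J\geqslant(1-\delta)s_2(\bd\eta).
\]
The first inequality shows that $\bd n=\bd a_3(\bd\eta)$ and $J=s_1(\bd\eta)s_2(\bd\eta)$. The third then gives $s_1(\bd\eta)\geqslant1-\delta$.

For the curvatures we argue as in \cite{Anicic18}. Let $t=\pm\eps/\delta$ and $\bd\eta_t:=\bd\eta+t\bd n$. The functions
\begin{align*}
\bd n\cdot(\partial_1\bd\eta_t\wedge\partial_2\bd\eta_t)&=(1-t\kappa_1(\bd\eta))(1-t\kappa_2(\bd\eta))\sqrt{a(\bd\eta)},\\
\bd n\cdot(\partial_1\bd\eta_t\wedge\partial_2\bd\eta+\partial_1\bd\eta\wedge\partial_2\bd\eta_t)&=(2-t\kappa_1(\bd\eta)-t\kappa_2(\bd\eta))\sqrt{a(\bd\eta)}
\end{align*}
are weak-$*$ limits of the corresponding nonnegative functions for $\bd\psi^i$. Hence $1-t\kappa_\alpha(\bd\eta)\geqslant0$ for both values of $t$.
\medskip

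(ii) \emph{With $\bd\zeta^i:=\bd\psi^i-\bd\eta$, $\bd\mu^i:=\bd d^i-\bd n$ and $Z^i:=Z(\bd\psi^i)-Z(\bd\eta)$, we have}
\begin{equation}\label{garding}
\int_\omega\big\{|\nabla\bd\zeta^i|^2+\eps^2|\nabla\bd\mu^i|^2\big\}\dx\leqslant C\int_\omega|Z^i|^2\dx+o(1).
\end{equation}

The proof of \eqref{point} uses only bounds on $(a_{\alpha\beta})$, on its inverse and on $(\eps b_{\alpha\beta})$, so \eqref{point} applies to $\bd\psi^i$ and $\bd\eta$. The rotation which it provides maps $\bd n$ to $\bd d^i$. It is therefore within $C|\bd\mu^i|$ of a rotation $\bd Q$ about $\bd n$. With $\sigma^i:=|Z^i|+|\bd\mu^i|$, we get
\[
|\nabla\bd\zeta^i-(\bd Q-\bd I)\nabla\bd\eta|+\eps|\nabla\bd\mu^i-(\bd Q-\bd I)\nabla\bd n|\leqslant C\sigma^i.
\]
The restriction of $\bd Q-\bd I$ to the tangent plane has determinant $\frac12|\bd Q-\bd I|^2$. Consequently,
\[
\tfrac12|\bd Q-\bd I|^2\leqslant\frac{\bd n\cdot(\partial_1\bd\zeta^i\wedge\partial_2\bd\zeta^i)}{\sqrt{a(\bd\eta)}}+C\sigma^i(\sigma^i+|\bd Q-\bd I|).
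\]
We absorb the last term by Young's inequality and integrate. Since $\partial_1\bd\zeta^i\wedge\partial_2\bd\zeta^i\rightharpoonup\bd0$ weakly-$*$ and $\bd\mu^i\to\bd0$ uniformly, this gives
\[
\int_\omega|\bd Q-\bd I|^2\dx\leqslant C\int_\omega|Z^i|^2\dx+o(1).
\]
As $|\nabla\bd\eta|+\eps|\nabla\bd n|\leqslant C$, inequality \eqref{garding} follows.
\medskip

(iii) \emph{The deformation $\bd\eta$ is a minimizer.}

Since $W_K$ is quadratic,
\[
W_K(Z(\bd\psi^i))=W_K(Z(\bd\eta))+D_ZW_K(Z(\bd\eta))\cdot Z^i+W_K(Z^i).
\]
By \eqref{expand}, $Z^i$ is the sum of a term linear in $(\nabla\bd\zeta^i,\nabla\bd\mu^i)$, which tends weakly-$*$ to zero, and of a term bounded by $C(|\nabla\bd\zeta^i|^2+\eps^2|\nabla\bd\mu^i|^2)$. Moreover $|D_ZW_K(Z(\bd\eta))|\leqslant C\delta$. Using \eqref{garding} and the weak continuity of $L$, we obtain
\[
I_K(\bd\psi^i)\geqslant I_K(\bd\eta)+(c-C\delta)\int_\omega|Z^i|^2\dx+o(1).
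\]
The constants $c$ and $C$ depend only on the quantities listed in the statement. If $C\delta_0\leqslant c$, it follows that $I_K(\bd\eta)=\inf_{\V^\eps_\delta}I_K$.
\end{proof}

For general loads, the constraints which define $\V^\eps_\delta$ may be active, and we claim no equilibrium equation. Under the assumptions of Theorem~\ref{main}, and for $\eps$ small enough, they are not active: the minimizers of Koiter's energy over $\V^\eps_\delta$ and over $\V^\eps$ are the same.

\end{document}
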